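# Carleson measures for Hardy–Sobolev, Besov and Triebel–Lizorkin spaces on the unit ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Carleson measures of the holomorphic Hardy–Sobolev, Besov and Triebel–Lizorkin spaces on the unit ball of $\mathbb C^n$, for every $1<p<\infty$ and every positive smoothness $s$. In the range $n-sp\ge1$, where positive potential theory fails, a characterization was previously available for $p=2$. For $p\le2$, a single $T1$ testing condition is necessary and sufficient. For $p>2$, it must be supplemented by a packing condition. We also characterize the embeddings into $L^q(\mu)$ for $1\le q<p$.

## 1. Introduction

### The problem

Let $\mathbb B$ be the unit ball of $\mathbb C^n$, $\mathbb S$ its boundary, $\sigma$ normalized surface measure, and $R$ the radial derivative. Put
$$\rho(z,w)=|1-\langle z,w\rangle|,\qquad \delta(w)=1-|w|^2,\qquad d\lambda=\delta^{-n-1}d\mathrm{vol}.$$
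Let $\Gamma(\zeta)=\{w:\rho(w,\zeta)<A\delta(w)\}$, with $A$ fixed and large. The tent norm and the holomorphic Triebel–Lizorkin norm are
$$\|h\|_{T^p_r}=\Big\|\Big(\int_{\Gamma(\cdot)}|h|^r d\lambda\Big)^{1/r}\Big\|_{L^p(\sigma)},\qquad \|f\|_{F^s_{p,r}}=\|\delta^{m-s}(I+R)^mf\|_{T^p_r}.$$
Here $m>s$ is a nonnegative integer, and different choices give equivalent norms. The space $F^s_{p,2}$ is the Hardy–Sobolev space $H^p_s=\{f:(I+R)^sf\in H^p\}$, and $F^s_{p,p}$ is the Besov space [OF].

Let $\mu\neq0$ be a finite positive Borel measure on $\overline{\mathbb B}$. We call $\mu$ **$q$-Carleson** for $X=F^s_{p,r}$ if
$$\|f\|_{L^q(\mu)}\le C\|f\|_X$$
for all $f$ holomorphic near $\overline{\mathbb B}$. For measures on the open ball this means $X\subset L^q(\mu)$.

### Previous results

For $s<0$ these spaces are the analytic tent spaces. Their embeddings were studied by Luecking [Lu]. Aguilar-Hernández and Galanopoulos [AG] completed his theorem in the disc and extended it to tent-space targets.

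For $q>p$ and $sp<n$, a classical one-box condition gives the answer. The difficult case is $s\ge0$, $q\le p$, where the main results are the following.

* If $s>0$ and $n-sp<1$, the Carleson measures for $H^p_s$ are those of the positive potential with kernel $\rho^{s-n}$, and similarly for Besov spaces. See Ahern–Cohn [AC], Cohn–Verbitsky [CV] and Cascante–Ortega [CO]. This equivalence breaks down when $n-sp\ge1$.
* For $p=q=r=2$, Arcozzi, Rochberg and Sawyer [ARS2] treated $n-2s\le1$, which includes the Drury–Arveson space. Tchoundja [Tc] and Volberg–Wick [VW] settled the remaining range by $T1$ theorems for the reproducing kernel.
* Hu and Zhou [HZ1] recently settled the case $n=1$, $s=0$, $p=q=r>2$, which is the Dirichlet-type space $\mathcal D^p_{p-1}$. They use a packing energy and a Haar energy. In [HZ2] they describe the embeddings of the Bloch space of the disc by a matrix capacity.

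To my knowledge, no characterization was known for $H^p_s$ or $F^s_{p,p}$ when $s>0$, $n-sp\ge1$ and $1<p\ne2$. We give one.

### Results

Throughout, $X=F^s_{p,r}$, where
$$1<p,r<\infty,\qquad\text{and either } s>0,\ \text{ or } s=0\text{ and } r=p.$$

A *ball* is a set $B=B(\zeta,t)=\{z\in\overline{\mathbb B}:\rho(z,\zeta)\le t\}$ with $\zeta\in\mathbb S$. We write $\kappa B=B(\zeta,\kappa t)$.

Fix dyadic cubes on $\mathbb S$ [HK]. These are nested Borel partitions $\mathcal D_k$, $k\ge0$, with $\mathcal D_0=\{\mathbb S\}$. A cube $Q\in\mathcal D_k$ has size $\ell(Q)=\eta^k$, where $0<\eta<1$ is fixed, and a centre $\zeta_Q$ with
$$\mathbb S\cap B(\zeta_Q,c\ell(Q))\subset Q\subset B(\zeta_Q,C\ell(Q)).$$
Thus $\sigma(Q)\approx\ell(Q)^n$. For cubes, $Q\subset P$ means that $Q$ is $P$ or a descendant of $P$. Put
$$\widehat Q=\{\varrho\zeta:\zeta\in Q,\ 0\le1-\varrho\le\ell(Q)\},\qquad \Theta_Q=\frac{\mu(\widehat Q)}{\ell(Q)^{n-sp}}.$$

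**Theorem 1.** *If $p\le2$, then $\mu$ is $p$-Carleson for $X$ if and only if*
$$\Big|\int_Bf\,d\mu\Big|\le C\mu(B)^{1/p'}\|f\|_X\tag{T}$$
*for all balls $B$ and all $f$ holomorphic near $\overline{\mathbb B}$. If $p>2$, then $\mu$ is $p$-Carleson for $X$ if and only if (T) holds and*
$$\sum_{Q\subset P}\Theta_Q^{2/(p-2)}\mu(\widehat Q)\le C\mu(\widehat P)\qquad\text{for all cubes }P.\tag{P}$$
*Condition (P) cannot be omitted in general.*

For $0<s<n$, the kernel $(1-\langle z,\zeta\rangle)^{s-n}$ maps $L^p(\sigma)$ boundedly onto $H^p_s$ (see [CO]). For $X=H^p_s$, condition (T) therefore reads
$$\Big\|\int_B\frac{d\mu(z)}{(1-\langle\,\cdot\,,z\rangle)^{n-s}}\Big\|_{H^{p'}}^{p'}\le C\mu(B).$$
This is the Kerman–Sawyer condition [KS] with the holomorphic kernel in place of the positive one.

The next theorem covers $q\le p$ and uses a single transform of $\mu$. Put $M_0=(n+2)(q+4)$ and fix an integer $N\ge M_0+3$. Define
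$$\psi_w(z)=\Big(\frac{\delta(w)}{1-\langle z,w\rangle}\Big)^N,\qquad \check\mu(w)=\int\psi_w\,d\mu,\qquad \mathcal E(B)=\big\|1_B\,\delta^{s-n}\check\mu\big\|_{T^{p'}_{r'}}^{p'}.$$
For Besov spaces, $\mathcal E(B)\approx\int_{B}|\check\mu|^{p'}\delta^{(s-n)p'-1}d\mathrm{vol}$.

A ball is *$M$-doubling* if $\mu(\kappa B)\le\kappa^M\mu(B)$ for all $\kappa\ge1$. It is *doubling* if it is $(N-2)$-doubling. Finally, set
$$\Delta_\mu(z)=\sup_{\widehat Q\ni z}\Theta_Q\quad(p\le2),\qquad \Delta_\mu(z)=\Big(\sum_{\widehat Q\ni z}\Theta_Q^{2/(p-2)}\Big)^{(p-2)/2}\quad(p>2).$$

**Theorem 2.** *Let $1\le q\le p$. Then $\mu$ is $q$-Carleson for $X$ if and only if both of the following conditions hold.*

**(S)** *If $q<p$, then $\Delta_\mu\in L^{q/(p-q)}(\mu)$. If $q=p\le2$, then $\sup_Q\Theta_Q<\infty$. If $q=p>2$, then (P) holds.*

**(E)** *If $q=1$, then $\mathcal E(\overline{\mathbb B})<\infty$. If $q>1$, then*
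$$\mathcal E(B)\le\mu(B)\inf_B\Phi\qquad\text{for every doubling ball }B,$$
*where $\Phi$ is a constant if $q=p$, and $\Phi$ is some function in $L^{q(p-1)/(p-q)}(\mu)$ if $q<p$.*

Both theorems come from Theorem 6. It shows, for every $0<q<\infty$, that the embedding is equivalent to the boundedness of two positive operators.

The idea is to subtract from each holomorphic atom a multiple of a positive bump with the same $\mu$-integral. The remainders behave like martingale differences for an arbitrary measure $\mu$ (Proposition 5), and the bumps form a drift. Hu and Zhou [HZ1] use a splitting into martingale and drift in the disc, after passing to Haar series. Our splitting acts directly on the holomorphic atoms. The use of Khintchine's inequality follows [Lu], and doubling balls are a standard device of nonhomogeneous harmonic analysis.

Implicit constants depend only on the fixed parameters and on the constants in the hypotheses.

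## 2. Preliminaries

### Molecules

The function $d=\rho^{1/2}$ satisfies the triangle inequality on $\overline{\mathbb B}$ [Ru, 5.1.2]. Hence, if $B'$ meets $B$ and has no larger radius, then $B'\subset9B$.

We have $|z-y|^2\le2\rho(z,y)$ and $\delta(z)\le2\rho(z,y)$. Writing $w=(w-z)+z$ gives
$$|\langle z-y,w\rangle|\le2d(z,y)d(z,w)+3d(z,y)^2.\tag{1}$$

The sets $W_Q=\{\varrho\zeta:\zeta\in Q,\ \eta\ell(Q)<1-\varrho\le\ell(Q)\}$ partition $\mathbb B$, and $\lambda(W_Q)\approx1$. Put
$$\phi_Q(z)=\big(1+d(z,\zeta_Q)\,\ell(Q)^{-1/2}\big)^{-2}.$$
An *$M$-molecule* for $Q$ is a Borel function $\theta$ on $\overline{\mathbb B}$ such that
$$|\theta|\lesssim\phi_Q^M,\qquad|\theta(z)-\theta(y)|\lesssim\frac{d(z,y)}{\ell(Q)^{1/2}}\big(\phi_Q^M(z)+\phi_Q^M(y)\big).$$
The function $\phi_Q^M$ is an example.

For $w\in W_Q$ we have $\delta(w)\approx\ell(Q)$ and $\rho(z,w)\approx\ell(Q)+\rho(z,\zeta_Q)$, so $|\psi_w|\approx\phi_Q^N$. Moreover $\psi_w$ is an $N$-molecule for $Q$. The difference estimate is trivial if $d(z,y)\ge\ell(Q)^{1/2}$, and otherwise follows from (1).

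### Sequences

Sequences $a=(a_Q)$ are nonnegative and, except in Lemma 3(b), finitely supported. Put
$$\|a\|_{(r)}=\Big\|\Big(\sum_Q(\ell(Q)^{-s}a_Q)^r1_Q\Big)^{1/r}\Big\|_{L^p(\sigma)},$$
with a supremum in the definition of $\|a\|_{(\infty)}$. We abbreviate $\|a\|=\|a\|_{(r)}$.

Let $\mathcal M$ be the nonisotropic Hardy–Littlewood maximal operator on $(\mathbb S,\sigma)$. By the Fefferman–Stein inequality [GLY], it is bounded on $L^p(\ell^r)$ for $1<p<\infty$ and $1<r\le\infty$. Two standard consequences are
$$\|h\|_{T^p_r}\approx\Big\|\Big(\sum_Q\|h\|_{L^r(W_Q,\lambda)}^r1_Q\Big)^{1/r}\Big\|_{L^p(\sigma)},\tag{2}$$
$$\sup_{\|a\|\le1}\sum_Qa_Qy_Q\approx\Big\|\Big(\sum_Q(\ell(Q)^{s-n}y_Q)^{r'}1_Q\Big)^{1/r'}\Big\|_{L^{p'}(\sigma)}\qquad(y_Q\ge0).\tag{3}$$

Write $g_k=\sum_{Q\in\mathcal D_k}a_Q1_Q$. Let $L>n$ and $P\in\mathcal D_j$. If $z\in W_P$, or if $z\in\widehat P$ and $k\le j$, then
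$$\sum_{Q\in\mathcal D_k}a_Q\phi_Q(z)^L\lesssim\eta^{(k-j)_+(L-n)}\inf_P\mathcal Mg_k.\tag{4}$$
Indeed, for $\zeta\in P$ and $t=\eta^{\min(j,k)}$, the left side is comparable to
$$\eta^{k(L-n)}\int_{\mathbb S} g_k(\xi)\,(t+\rho(\zeta,\xi))^{-L}d\sigma(\xi).$$

### Atoms

An *atom* for $Q$ is a function $\Psi_Q=\int_{W_Q}h(w)\psi_w\,d\lambda(w)$ with $\|h\|_{L^r(W_Q,\lambda)}\le1$. Atoms are $N$-molecules. Set
$$b_Q=\|\check\mu\|_{L^{r'}(W_Q,\lambda)}.$$
Every atom satisfies $|\int\Psi_Qd\mu|\le b_Q$. By duality, some atom satisfies $\int\Psi_Qd\mu=b_Q$. We call such an atom *extremal*.

**Lemma 3.**

(a) *If $f=\int\psi_w\,d\alpha(w)$, where $\alpha$ is a complex measure with $|\alpha|(W_Q)\le a_Q$, then $\|f\|_X\lesssim\|a\|$. In particular, $\|\sum a_Q\Psi_Q\|_X\lesssim\|a\|$ for any atoms $\Psi_Q$.*

(b) *Every $f$ holomorphic near $\overline{\mathbb B}$ can be written as $\sum a_Q\Psi_Q$, with atoms $\Psi_Q$ and $\|a\|\lesssim\|f\|_X$. The series converges absolutely and uniformly on $\overline{\mathbb B}$.*

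*Proof.* (a) For $w\in W_Q$ we have $|(I+R)^m\psi_w|\lesssim\ell(Q)^{-m}\phi_Q^{N+m}$. By (4), on $W_P$ with $P\in\mathcal D_j$,
$$\delta^{m-s}|(I+R)^mf|\lesssim\sum_k\eta^{(j-k)(m-s)+(k-j)_+(N+m-n)}\inf_P\mathcal M(\eta^{-ks}g_k).$$
The coefficients decay geometrically in $|j-k|$. Apply (2), Young's inequality and the Fefferman–Stein inequality.

(b) The operator $\mathcal R=\prod_{j=0}^{m-1}(I+R/(N+j))$ is injective on holomorphic functions. It maps $(1-\langle z,w\rangle)^{-N}$ to $(1-\langle z,w\rangle)^{-N-m}$. The weighted Bergman reproducing formula for $\mathcal Rf$ therefore gives
$$f=\int h(w)\psi_w\,d\lambda(w),\qquad h=c\,\delta^m\mathcal Rf.$$
We have $\|\delta^{-s}h\|_{T^p_r}\lesssim\|f\|_X$, since the lower-order terms are norms of $f$ in spaces of lower smoothness. Take $a_Q=\|h\|_{L^r(W_Q,\lambda)}$ and use (2). Convergence follows from $a_Q\le C_f\ell(Q)^m$ and $\sum_{Q\in\mathcal D_k}\phi_Q^N\lesssim1$. ∎

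From now on $L=n+1$. Define
$$Sa=\Big(\sum_Qa_Q^21_{\widehat Q}\Big)^{1/2},\qquad A_k=\sum_{Q\in\mathcal D_k}a_Q\phi_Q^L,\qquad\widetilde Sa=\Big(\sum_kA_k^2\Big)^{1/2}.$$

**Lemma 4.** *For each $a$ there is a sequence $\tilde a$ with $\widetilde Sa\lesssim S\tilde a$, $\|\tilde a\|\lesssim\|a\|$ and $\|\tilde a\|_{(\infty)}\lesssim\|a\|_{(\infty)}$.*

*Proof.* For $P\in\mathcal D_j$ put $\tilde a_P=\sum_{k\ge j}\eta^{k-j}\inf_P\mathcal Mg_k$. By (4), $A_j\lesssim\tilde a_P$ on $\widehat P$, and $\sum_{k\ge j}A_k\lesssim\tilde a_P$ on $W_P$. This gives the pointwise bound. The norm bounds follow from Young's inequality and the Fefferman–Stein inequality. ∎

## 3. A square function inequality for arbitrary measures

The following inequality needs no doubling or growth assumption on $\mu$. Its proof imitates the Itô-formula proof of the Burkholder–Davis–Gundy inequality. Smoothness of the molecules takes the place of a filtration.

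**Proposition 5.** *Let $0<q<\infty$ and $M\ge M_0$. If the $\theta_Q$ are $M$-molecules with $\int\theta_Q\,d\mu=0$, then*
$$\Big\|\sum_Qa_Q\theta_Q\Big\|_{L^q(\mu)}\lesssim\|\widetilde Sa\|_{L^q(\mu)}.$$

*Proof.* We may assume that $\theta_Q$ is real and $|\theta_Q|\le\phi_Q^M$. Suppose $a$ is supported in generations $0,\dots,K$. Put
$$f_k=\sum_{Q\in\mathcal D_k}a_Q\theta_Q,\qquad Z_k=\sum_{j\le k}f_j,\qquad Z_{-1}=0,\qquad Z^*=\max_k|Z_k|.$$
Then $|f_k|\le A_k$. For $\varepsilon>0$ define
$$u_k=Z_k-\min_{-1\le j\le k}Z_j,\qquad v_k=\Big(\varepsilon^2+\sum_{j\le k}A_j^2\Big)^{1/2},\qquad\bar A_k=\sum_{j\le k}\eta^{(k-j)/2}A_j.$$
We have
$$u_{-1}=0,\qquad u_k=(u_{k-1}+f_k)_+,\qquad u_k\le2Z^*,\qquad A_k\le\bar A_k\lesssim v_k.$$
If $u'_k$ is defined in the same way from the molecules $-\theta_Q$, then $Z^*\le u_K+u'_K$.

Let $V_k=(u_{k-1},v_k)\in[0,\infty)^2$, and let $G(u,v)=qu(u^2+v^2)^{q/2-1}$.

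*Step 1: one increment.* Since $|f_k|\le v_k$, the Euclidean norm is comparable to $|V_k|$ on the segment from $V_k$ to $(u_{k-1}+f_k,v_k)$. Taylor's formula gives
$$|(u_k,v_k)|^q\le|(u_{k-1}+f_k,v_k)|^q\le|V_k|^q+G(V_k)f_k+C|V_k|^{q-2}A_k^2.$$
Also $|(u_{k-1},v_{k-1})|^2=|V_k|^2-A_k^2$, and $1-(1-x)^{q/2}\le\max(1,q/2)\,x$ for $0\le x\le1$. Hence
$$|(u_k,v_k)|^q-|(u_{k-1},v_{k-1})|^q\le G(V_k)f_k+C|V_k|^{q-2}A_k^2.\tag{5}$$

*Step 2: cancellation.* For $z,y\in\overline{\mathbb B}$ put $\Lambda=1+d(z,y)\eta^{-k/2}$. If $P\in\mathcal D_j$ and $j\le k$, then $\phi_P(y)\le\Lambda^2\phi_P(z)$. Both $\theta_P$ and $\phi_P^L$ are $L$-molecules, so
$$|f_j(z)-f_j(y)|+|A_j(z)-A_j(y)|\lesssim\Lambda^{2L+1}\eta^{(k-j)/2}A_j(z).$$
Summing over $j\le k$ gives
$$|V_k(z)-V_k(y)|\lesssim\Lambda^{2L+1}\bar A_k(z).$$
In particular $|V_k(y)|\lesssim\Lambda^{2L+1}|V_k(z)|$, and the same holds with $z$ and $y$ exchanged.

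On a segment in $[0,\infty)^2$, the norm is at least $2^{-1/2}$ times the smaller of the norms of the endpoints. Since $|\nabla G(V)|\lesssim|V|^{q-2}$, it follows that
$$|G(V_k(z))-G(V_k(y))|\lesssim\Lambda^{(2L+1)(1+|q-2|)}|V_k(z)|^{q-2}\bar A_k(z).$$

Take $y=\zeta_Q$ with $Q\in\mathcal D_k$, so that $\Lambda=\phi_Q(z)^{-1/2}$. By the choice of $M_0$, we have $M-(L+\frac12)(1+|q-2|)\ge L$. Using $\int\theta_Qd\mu=0$, we obtain
$$\Big|\int G(V_k)f_k\,d\mu\Big|\le\sum_{Q\in\mathcal D_k}a_Q\int\big|G(V_k)-G(V_k(\zeta_Q))\big|\phi_Q^M\,d\mu\lesssim\int|V_k|^{q-2}\bar A_kA_k\,d\mu.$$

*Step 3: summation.* Integrating (5) and summing over $k$ gives
$$\int u_K^q\,d\mu\lesssim\int\Big(\varepsilon^q+\sum_{k\le K}|V_k|^{q-2}\bar A_k^2\Big)d\mu.$$
The analogous bound holds for $u'_K$. Note that $\bar A_k^2\lesssim\sum_{j\le k}\eta^{(k-j)/2}A_j^2$.

If $q\le2$, then $|V_k|^{q-2}\le v_j^{q-2}$ for $j\le k$. The sum is thus at most $C\sum_jv_j^{q-2}(v_j^2-v_{j-1}^2)\lesssim v_K^q$.

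If $q>2$, we get $\int(Z^*)^qd\mu\lesssim\int(Z^*+v_K)^{q-2}v_K^2\,d\mu$. All these functions are bounded, so Hölder's inequality allows us to absorb $Z^*$.

In both cases $\|Z^*\|_{L^q(\mu)}\lesssim\|v_K\|_{L^q(\mu)}$. Let $\varepsilon\to0$. ∎

## 4. Reduction to two positive operators

Fix $M$ with $M_0\le M<N$. For each cube $Q$, choose $t_Q$ maximizing
$$t^{-M}\mu(B(\zeta_Q,t))\qquad\text{over }t\ge\ell(Q).$$
A maximizer exists because this function is upper semicontinuous and tends to zero. The ball $B_Q=B(\zeta_Q,t_Q)$ is $M$-doubling and has positive measure. Summing over dyadic annuli gives
$$\int\phi_Q^Nd\mu\lesssim\sum_{j\ge0}2^{-jN}\mu\big(B(\zeta_Q,2^j\ell(Q))\big)\lesssim\Big(\frac{\ell(Q)}{t_Q}\Big)^M\mu(B_Q).\tag{6}$$

For $\kappa\ge1$ define the drift operator
$$D_\kappa a=\sum_Qa_Qb_Q\frac{1_{\kappa B_Q}}{\mu(B_Q)}.$$
We call an operator $T$ on sequences *bounded* if $\|Ta\|_{L^q(\mu)}\lesssim\|a\|$.

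**Theorem 6.** *Let $0<q<\infty$. If $S$ and $D_4$ are bounded, then $\mu$ is $q$-Carleson for $X$. Conversely, if $\mu$ is $q$-Carleson for $X$, then $S$ and every $D_\kappa$ are bounded.*

*Proof.* Given $\kappa\ge1$, put
$$\chi_Q=\min\big\{1,\ \big(2-d(\cdot,\zeta_Q)(\kappa t_Q)^{-1/2}\big)_+\big\}.$$
Then $1_{\kappa B_Q}\le\chi_Q\le1_{4\kappa B_Q}$, so $\int\chi_Qd\mu\approx\mu(B_Q)$. For atoms $\Psi_Q$ define
$$\beta_Q=\frac{\int\Psi_Q\,d\mu}{\int\chi_Q\,d\mu},\qquad\theta_Q=\Psi_Q-\beta_Q\chi_Q.$$

By (6), $|\beta_Q|\lesssim(\ell(Q)/t_Q)^M$, and this is $\lesssim\phi_Q^M$ on $4\kappa B_Q$. Also $|\chi_Q(z)-\chi_Q(y)|\le d(z,y)\ell(Q)^{-1/2}$. Hence $\theta_Q$ is an $M$-molecule with $\mu$-integral zero. If $S$ is bounded, Proposition 5 and Lemma 4 give
$$\Big\|\sum a_Q\Psi_Q-\sum a_Q\beta_Q\chi_Q\Big\|_{L^q(\mu)}\lesssim\|a\|.\tag{7}$$

For sufficiency take $\kappa=1$. Then $|\sum a_Q\beta_Q\chi_Q|\le D_4a$. Apply (7) to the finite partial sums of the series in Lemma 3(b).

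For necessity, choose points $w_Q\in W_Q$ and apply the embedding to $\sum\pm a_Q\psi_{w_Q}$. Since $|\psi_{w_Q}|\gtrsim1$ on $\widehat Q$, Lemma 3(a) and Khintchine's inequality show that $S$ is bounded. Now use extremal atoms in (7). For these, $\beta_Q\ge0$ and $\sum a_Q\beta_Q\chi_Q\gtrsim D_\kappa a$. Lemma 3(a) and the embedding then show that $D_\kappa$ is bounded. ∎

## 5. The operator $S$

**Lemma 7.** *Let $s>0$. The validity of $\|Sa\|_{L^q(\mu)}\lesssim\|a\|_{(r)}$ does not depend on $r\in[1,\infty]$.*

*Proof.* Let $\mathcal P_i$ consist of the maximal cubes with $\ell(Q)^{-s}a_Q>2^i$. Put $a'_P=\ell(P)^s\sum_{i:P\in\mathcal P_i}2^i$. Then
$$\sum_P\ell(P)^{-s}a'_P1_P\le2\sup_Q\ell(Q)^{-s}a_Q1_Q,$$
so $\|a'\|_{(1)}\le2\|a\|_{(\infty)}$. Each $Q$ lies in a cube $P$ with $a_Q\le2(\ell(Q)/\ell(P))^sa'_P$. Summing a geometric series gives $Sa\lesssim Sa'$. ∎

It remains to treat a Hardy inequality on a tree. Such results are known (compare [ARS1], [COV]), and we include a proof.

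**Proposition 8.** *For $0<q\le p$, the operator $S$ is bounded if and only if (S) holds.*

*Proof.* By Lemma 7 we may take $r=p$. Put $u=p/2$, $v=q/2$, $x_Q=a_Q^2$ and $\omega_Q=\ell(Q)^{n-sp}$. Boundedness of $S$ means
$$\Big\|\sum x_Q1_{\widehat Q}\Big\|_{L^v(\mu)}\lesssim\Big(\sum x_Q^u\omega_Q\Big)^{1/u}.\tag{8}$$
We discard the cubes with $\mu(\widehat Q)=0$.

*Case $v=u\le1$.* Testing on one cube shows that $\sup\Theta_Q<\infty$ is necessary. Subadditivity of $x\mapsto x^u$ shows that it is sufficient.

*Case $v=u>1$.* The dual form of (8) is
$$\sum_Q\Theta_Q^{u'-1}\mu(\widehat Q)\Big(\frac1{\mu(\widehat Q)}\int_{\widehat Q}g\,d\mu\Big)^{u'}\lesssim\int g^{u'}d\mu\qquad(g\ge0).$$
Since $u'-1=2/(p-2)$, this is equivalent to (P) by the dyadic Carleson embedding theorem.

*Case $v<u$.* Pointwise,
$$\Big(\sum x_Q1_{\widehat Q}\Big)^u\le\Delta_\mu\sum x_Q^u\Theta_Q^{-1}1_{\widehat Q}.$$
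The last sum has integral $\sum x_Q^u\omega_Q$, so Hölder's inequality gives sufficiency.

For necessity, keep only finitely many generations. Let $\Delta$ be the corresponding truncation of $\Delta_\mu$, and put $J=\int\Delta^{v/(u-v)}d\mu<\infty$. We shall find $x$ such that
$$\sum x_Q^u\omega_Q\lesssim J\lesssim\int\Big(\sum x_Q1_{\widehat Q}\Big)^vd\mu.\tag{9}$$
Then (8) gives $J\lesssim1$, and monotone convergence finishes the proof.

If $u\le1$, let $\mathcal P_i$ consist of the maximal cubes with $\Theta_Q>2^i$. Put $x_Q=\sup\{2^{i/(u-v)}:Q\in\mathcal P_i\}$, with $\sup\emptyset=0$. Then (9) follows from
$$\sum_{Q\in\mathcal P_i}\omega_Q\le2^{-i}\mu(\Delta>2^i),\qquad\sum x_Q1_{\widehat Q}\gtrsim\Delta^{1/(u-v)}.$$

If $u>1$, put $\alpha=(v-1)/(u-v)$ and
$$x_Q=\Theta_Q^{u'-1}\Big(\sum_{P\supset Q}\Theta_P^{u'-1}\Big)^\alpha.$$
For positive numbers $y_k$ and $\beta>-1$ we have $\sum_ky_k(y_0+\dots+y_k)^\beta\approx(\sum_ky_k)^{1+\beta}$. Apply this along the chain of boxes containing a point, with $\beta=\alpha$ and with $\beta=\alpha u$. Since $(1+\alpha)v=1+\alpha u=v(u-1)/(u-v)>0$, we obtain (9). ∎

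## 6. The drift, and the proof of Theorem 2

### Doubling balls

Summing over annuli shows that a doubling ball $B=B(\zeta,t)$ satisfies
$$\int\Big(\frac t{t+\rho(z,\zeta)}\Big)^Nd\mu(z)\lesssim\mu(B).\tag{10}$$

**Lemma 9.** *Let $B=B(\zeta,t)$ be $M$-doubling and $\kappa\ge1$. Suppose that $B(\zeta',t')$ meets $\kappa B$ and $t'\le\kappa t$. If $t^*$ maximizes $x^{-M-1}\mu(B(\zeta',x))$ over $x\ge t'$, then $B(\zeta',t^*)\subset C_\kappa B$.*

*Proof.* At $x=9\kappa t$ the function is at least $(9\kappa t)^{-M-1}\mu(B)$. For larger $x$ it is at most $x^{-M-1}(9x/t)^M\mu(B)$. Hence $t^*\lesssim t$. ∎

### A discrete form of the energy

Given $B=B(\zeta,t)$, let $k\ge0$ be the least integer with $\eta^k\le t$. The boundedly many cubes of $\mathcal D_k$ that meet $B$ are the *top cubes* of $B$. Let $\mathcal T(B)$ consist of these cubes and all their descendants. It contains every cube $Q$ that meets $B$ and has $\ell(Q)\le t$.

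For a family $\mathcal A$ of cubes put
$$c_Q=\ell(Q)^{s-n}b_Q,\qquad U[\mathcal A]=\Big(\sum_{Q\in\mathcal A}c_Q^{r'}1_Q\Big)^{1/r'}.$$
By (2), there is a constant $\kappa_0\ge1$ such that
$$\mathcal E(B)\lesssim\|U[\mathcal T(\kappa_0B)]\|_{L^{p'}(\sigma)}^{p'},\qquad\|U[\mathcal T(B)]\|_{L^{p'}(\sigma)}^{p'}\lesssim\mathcal E(\kappa_0B).\tag{11}$$

We shall repeatedly use the following geometric-series bound, valid for any Borel sets $E_i$ and any $\beta,\gamma>0$:
$$\int\Big(\sum_i2^{i\beta}1_{E_i}\Big)^\gamma d\mu\lesssim\sum_i2^{i\beta\gamma}\mu(E_i).\tag{12}$$

The next lemma is needed only when $r\ne p$, as happens for Hardy–Sobolev spaces.

**Lemma 10.** *Let $q>1$, suppose that $S$ is bounded, and fix $\kappa\ge1$. For $i\in\mathbb Z$ let $\mathcal B_i$ be a finite family of pairwise disjoint doubling balls, empty for all but finitely many $i$. Put*
$$\mathcal T_i=\bigcup_{B\in\mathcal B_i}\mathcal T(\kappa B),\qquad\Sigma=\sum_i2^{iq'}\sum_{B\in\mathcal B_i}\mu(B),\qquad Y_\beta=\big\|\,\|(2^iU[\mathcal T_i])_i\|_{\ell^\beta}\big\|_{L^{p'}(\sigma)}.$$
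*Then $Y_{r'}+\Sigma^{1/q'}\approx Y_{p'}+\Sigma^{1/q'}$.*

*Proof.* There is nothing to prove if $r=p$, so assume $s>0$. It suffices to show that $Y_1\lesssim Y_\infty+\Sigma^{1/q'}$.

Let $\Omega_i=\bigcup_{j\ge i}\mathcal T_j$ and $y_i=2^iU[\Omega_i\setminus\Omega_{i+1}]$. Then
$$y_i\le2^iU[\mathcal T_i]\le\sum_{j\ge i}2^{i-j}y_j.$$
Hence $Y_1\le2\|\sum y_i\|_{p'}$ and $\|\sup y_i\|_{p'}\le Y_\infty$.

Let $k_i(\zeta)$ be the first generation in which the cube containing $\zeta$ belongs to $\Omega_i$, with $k_i(\zeta)=\infty$ if there is none. The $k_i$ form an increasing sequence of stopping times for the dyadic filtration of $(\mathbb S,\sigma)$. Let $\mathcal F_i$ be the stopped $\sigma$-algebra at $k_i$. The function $y_i$ involves only the generations $k_i\le k<k_{i+1}$, so it is $\mathcal F_{i+1}$-measurable. The Burkholder–Rosenthal inequality for nonnegative adapted sequences ([Bu], [Hi]) states that
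$$\Big\|\sum y_i\Big\|_{p'}\lesssim\Big\|\sum\mathbb E(y_i\mid\mathcal F_i)\Big\|_{p'}+\|\sup y_i\|_{p'}.$$
It remains to bound the first term on the right by $C\Sigma^{1/q'}$.

The function $\mathbb E(y_i\mid\mathcal F_i)$ equals the average of $y_i$ on each maximal cube $P$ of $\Omega_i$, and vanishes elsewhere. If $P\in\Omega_{i+1}$, then $y_i=0$ on $P$. Otherwise $P$ is a top cube of $\kappa B$ for some $B\in\mathcal B_i$.

In the latter case we use $b_Q\lesssim\int\phi_Q^Nd\mu$ and
$$\sum_{Q\subset P,\ Q\in\mathcal D_k}\phi_Q^N\lesssim\phi_P^N.$$
Near $\widehat P$ this holds because the sum is bounded, and away from $\widehat P$ it follows by counting cubes. Since $s>0$, (10) gives
$$\int_Py_i\,d\sigma\lesssim2^i\sum_{Q\subset P}\ell(Q)^sb_Q\lesssim2^i\ell(P)^s\int\phi_P^Nd\mu\lesssim2^i\ell(P)^s\mu(B).$$

Let $\varphi\ge0$ with $\|\varphi\|_{L^p(\sigma)}=1$. Put $a_P=\ell(P)^s\sigma(P)^{-1}\int_P\varphi\,d\sigma$ for the top cubes of the balls $\kappa B$, $B\in\bigcup_i\mathcal B_i$, and $a_P=0$ for all other cubes. The maximal theorem gives $\|a\|_{(\infty)}\lesssim1$. By Lemmas 4 and 7, $\|\widetilde Sa\|_{L^q(\mu)}\lesssim1$.

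If $P$ is a top cube of $\kappa B$, then $\phi_P\gtrsim1$ on $B$, so $a_P\lesssim\inf_B\widetilde Sa$. By Hölder's inequality and (12),
$$\int\varphi\sum_i\mathbb E(y_i\mid\mathcal F_i)\,d\sigma\lesssim\sum_i2^i\sum_{B\in\mathcal B_i}\int_B\widetilde Sa\,d\mu\lesssim\Sigma^{1/q'}.\qquad∎$$

### Proof of Theorem 2

By Theorem 6 and Proposition 8, condition (S) is necessary and is equivalent to the boundedness of $S$. We assume it from now on.

If $q=1$, then $\|D_4a\|_{L^1(\mu)}\approx\sum a_Qb_Q$. By (2) and (3), $D_4$ is bounded exactly when $\mathcal E(\overline{\mathbb B})<\infty$, and Theorem 6 applies.

Let $q>1$. By (3), $D_\kappa$ is bounded if and only if, for all $g\ge0$,
$$\Big\|\Big(\sum_Q(c_Q\gamma_Q)^{r'}1_Q\Big)^{1/r'}\Big\|_{L^{p'}(\sigma)}\lesssim\|g\|_{L^{q'}(\mu)},\qquad\gamma_Q=\frac1{\mu(B_Q)}\int_{\kappa B_Q}g\,d\mu.\tag{13}$$
Put $\tau=q(p-1)/(p-q)\in(1,\infty]$. This is the exponent conjugate to $q'/p'$.

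**Sufficiency.** Assume (E). We use Theorem 6 with $M=N-3$, and prove (13) for $\kappa=4$. We may restrict the sum to a finite family of cubes.

For each $i$, consider the balls $B_Q$ with $2^i<\gamma_Q\le2^{i+1}$. Select greedily, in order of decreasing radius, a subfamily $\mathcal B_i$ for which the balls $4B$ are disjoint. Each such $B_Q$ then lies in $36B$ for some $B\in\mathcal B_i$ of no smaller radius, and so $Q\in\mathcal T(36B)$. In the notation of Lemma 10, with dilation factor $36$, the left side of (13) is at most $2Y_{r'}$.

Each $B\in\mathcal B_i$ satisfies $2^i\mu(B)\le\int_{4B}g\,d\mu$. Hölder's inequality, (12) and doubling give
$$\Sigma\le\int g\sum_i2^{i(q'-1)}\sum_{B\in\mathcal B_i}1_{4B}\,d\mu\lesssim\|g\|_{L^{q'}(\mu)}\Sigma^{1/q}.$$
Thus $\Sigma^{1/q'}\lesssim\|g\|_{L^{q'}(\mu)}$.

Each $B\in\mathcal B_i$ is $(N-3)$-doubling. By Lemma 9 there is a doubling ball $B'$ with $36\kappa_0B\subset B'\subset CB$. By (11) and (E),
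$$\int U[\mathcal T(36B)]^{p'}d\sigma\lesssim\mathcal E(B')\lesssim\int_B\Phi\,d\mu.$$
The families $\mathcal T(36B)$ are closed under passing to descendants, so $U[\mathcal T_i]=\max_{B\in\mathcal B_i}U[\mathcal T(36B)]$ pointwise. Therefore, by (12),
$$Y_{p'}^{p'}\lesssim\int\Phi\sum_i2^{ip'}\sum_{B\in\mathcal B_i}1_B\,d\mu\lesssim\|\Phi\|_{L^\tau(\mu)}\Sigma^{p'/q'}.$$
Lemma 10 now gives $Y_{r'}\lesssim\Sigma^{1/q'}$, which proves (13).

**Necessity.** Assume that $\mu$ is $q$-Carleson. We use Theorem 6 with $M=N-1$, so that (13) holds with $\kappa=1$. By Lemma 9 there is a constant $C_1$ such that
$$Q\cup B_Q\subset C_1B\qquad\text{whenever $B$ is doubling and }Q\in\mathcal T(\kappa_0B).$$

Take families $\mathcal B_i$ as in Lemma 10, with dilation factor $\kappa_0$. Suppose in addition that, for each $i$, the balls $C_1B$ with $B\in\mathcal B_i$ are disjoint. Put
$$g=\sum_i2^i\sum_{B\in\mathcal B_i}1_{C_1B}.$$
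Then $\gamma_Q\ge\sum_{i:Q\in\mathcal T_i}2^i$, and $\|g\|_{L^{q'}(\mu)}\lesssim\Sigma^{1/q'}$ by (12). So (13) gives $Y_{r'}\lesssim\Sigma^{1/q'}$, and Lemma 10 gives $Y_{p'}\lesssim\Sigma^{1/q'}$.

For fixed $i$, the functions $U[\mathcal T(\kappa_0B)]$ with $B\in\mathcal B_i$ have disjoint supports. By (11),
$$\sum_i2^{ip'}\sum_{B\in\mathcal B_i}\mathcal E(B)\lesssim\Sigma^{p'/q'}.\tag{14}$$
Taking a single ball gives $\mathcal E(B)\lesssim\mu(B)^{p'/q'}$. This proves (E) when $q=p$.

Suppose $q<p$. Let $\mathcal G_i$ be the family of doubling balls of radius at most $2$ with $\mathcal E(B)>2^{i(q'-p')}\mu(B)$. The restriction on the radius is harmless, since $B(\zeta,2)=\overline{\mathbb B}$. The Vitali covering lemma gives a countable subfamily $\mathcal G'_i$ such that the balls $C_1B$ are disjoint and
$$\bigcup\mathcal G_i\subset E_i:=\bigcup_{B\in\mathcal G'_i}C_2B.$$

For any finite selection from the families $\mathcal G'_i$, (14) gives $\Sigma\lesssim\Sigma^{p'/q'}$, and hence $\Sigma\lesssim1$. By doubling, $\sum_i2^{iq'}\mu(E_i)\lesssim1$. Since $\tau(q'-p')=q'$, the function
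$$\Phi=\sup_i2^{(i+1)(q'-p')}1_{E_i}$$
belongs to $L^\tau(\mu)$. By construction it satisfies (E). ∎

## 7. Proof of Theorem 1

Condition (T) is necessary by Hölder's inequality. For $p>2$, condition (P) is necessary by Theorem 2. For the converse, by Theorem 2 with $q=p$, it suffices to show that (T) implies both $\sup_Q\Theta_Q<\infty$ and (E).

*The size condition.* Let $B=B(\zeta,t)$ with $t$ small, and put $w=(1-C_0t)\zeta$. On $B$, the number $1-\langle z,w\rangle$ lies within $t$ of $C_0t$. If $C_0=C_0(N)$ is large, then $\operatorname{Re}\psi_w\gtrsim1$ on $B$. Lemma 3(a) gives $\|\psi_w\|_X\lesssim t^{n/p-s}$, so (T) yields
$$\mu(B)\lesssim t^{n-sp}.\tag{15}$$
For the remaining radii $t\le2$, (15) follows by taking $f=1$ in (T). In particular $\sup_Q\Theta_Q<\infty$.

*The energy condition.* Let $B=B(\zeta,t)$ be doubling, with $t\le2$. Let $a$ be supported in $\mathcal T(\kappa_0B)$, with $\|a\|\le1$. Put $f=\sum a_Q\Psi_Q$, using extremal atoms. Then
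$$\|f\|_X\lesssim1,\qquad\int f\,d\mu=\sum a_Qb_Q,\qquad a_Q\lesssim\ell(Q)^{s-n/p}.$$
If $C$ is large and $z\notin CB$, then
$$|f(z)|\lesssim\sum_{k:\ \eta^k\le\kappa_0t}\Big(\frac t{\eta^k}\Big)^n\eta^{k(s-n/p)}\Big(\frac{\eta^k}{\rho(z,\zeta)}\Big)^N\lesssim t^{s-n/p}\Big(\frac t{\rho(z,\zeta)}\Big)^N.$$
Use (T) on $CB$, and (10) and (15) on its complement. This gives
$$\sum a_Qb_Q\lesssim\mu(CB)^{1/p'}+t^{s-n/p}\mu(B)\lesssim\mu(B)^{1/p'}.$$
By (3) and (11), $\mathcal E(B)\lesssim\mu(B)$.

*Condition (P) cannot be omitted.* Let $n\ge2$, $p>2$ and $sp=n-1$. Let $\mu$ be arc length on the circle $\{e^{i\vartheta}e_1\}$.

Lemma 3(b) and (4) give $|f(z)|\lesssim\delta(z)^{-1/p}\|f\|_X$. A ball meets the circle in an arc $I$, and by subdividing we may assume $|I|\le1/2$. Write $\int_If\,d\mu$ as the contour integral of $f(ue_1)/(iu)$ over $I$. Move the contour to the other three sides of the Carleson square over $I$. This gives
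$$\Big|\int_If\,d\mu\Big|\lesssim\|f\|_X\Big(\int_0^{|I|}x^{-1/p}dx+|I|^{1-1/p}\Big)\lesssim|I|^{1/p'}\|f\|_X,$$
so (T) holds.

On the other hand, only $O(\eta^{-k})$ cubes of $\mathcal D_k$ meet the circle. Hence, for a small constant $c>0$, the cubes of $\mathcal D_k$ with $\Theta_Q\ge c$ carry at least half of the mass. Every generation thus contributes a fixed positive amount to the sum in (P) with $P=\mathbb S$, and (P) fails. ∎

## 8. Consequences

**Circle-invariant measures.** Suppose $\mu$ is invariant under $z\mapsto e^{i\vartheta}z$, and let $0<q\le p$. Then *$\mu$ is $q$-Carleson for $X$ if and only if (S) holds.*

Indeed, in this case $\check\mu=\mu(\overline{\mathbb B})\delta^N$, while $\mu(B_Q)\ge(t_Q/2)^M\mu(\overline{\mathbb B})$. Therefore $D_4a\lesssim\sum a_Q\ell(Q)^{N-M}\phi_Q^M\lesssim\widetilde Sa$. Apply Lemma 4, Theorem 6 and Proposition 8.

**The Bloch space.** Let $\mu$ be a finite measure on $\mathbb B$ and $0<q<\infty$. *The Bloch space of $\mathbb B$ embeds in $L^q(\mu)$ if and only if*
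$$\int_{\mathbb B}\Big(\sqrt{\log\frac e\delta}+\sum_Q\frac{b_Q}{\mu(B_Q)}1_{4B_Q}\Big)^qd\mu<\infty.$$

To see this, take $s=0$, $m=1$ and $r=2$. Lemmas 3 and 4 hold, with the same proofs, for the Bloch norm $\sup\delta|(I+R)f|$ and the sequence norm $\sup_Qa_Q$. Hence so does Theorem 6. By monotonicity it is enough to test $a\equiv1$, for which $Sa\approx(\log(e/\delta))^{1/2}$. This replaces the matrix capacity of [HZ2] by an explicit integral, valid in every dimension.

**Integration operators.** Let $T_gf(z)=\int_0^1f(tz)\,Rg(tz)\,dt/t$, so that $R(T_gf)=f\,Rg$. For $1<q\le p$ and $\beta<1$, the operator $T_g:X\to F^\beta_{q,q}$ is bounded exactly when $|Rg|^q\delta^{(1-\beta)q-1}d\mathrm{vol}$ is $q$-Carleson for $X$. Theorem 2 therefore characterizes these symbols $g$.

**The range $q<1$.** Here we do not give conditions as explicit as those of Theorem 2, but Theorem 6 still applies. One can also reduce to $q=1$. The space $X$ has type greater than one, so Maurey's factorization theorem [Ma] applies. It shows that $\mu$ is $q$-Carleson if and only if $g^{-1}d\mu$ is $1$-Carleson for some positive $g\in L^{q/(1-q)}(\mu)$.

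## References

[AC] P. Ahern, W. Cohn, *Exceptional sets for Hardy Sobolev functions, $p>1$*, Indiana Univ. Math. J. 38 (1989).

[AG] T. Aguilar-Hernández, P. Galanopoulos, *Average radial integrability spaces, tent spaces and integration operators*, arXiv preprint (2021).

[ARS1] N. Arcozzi, R. Rochberg, E. Sawyer, *Carleson measures for analytic Besov spaces*, Rev. Mat. Iberoamericana 18 (2002).

[ARS2] N. Arcozzi, R. Rochberg, E. Sawyer, *Carleson measures for the Drury–Arveson Hardy space and other Besov–Sobolev spaces on complex balls*, Adv. Math. 218 (2008).

[Bu] D. L. Burkholder, *Distribution function inequalities for martingales*, Ann. Probab. 1 (1973).

[CO] C. Cascante, J. M. Ortega, *Carleson measures for weighted Hardy–Sobolev spaces*, Nagoya Math. J. 186 (2007); and *Carleson measures for weighted holomorphic Besov spaces*, arXiv:math/0702823.

[COV] C. Cascante, J. M. Ortega, I. E. Verbitsky, *On $L^p$–$L^q$ trace inequalities*, J. London Math. Soc. 74 (2006).

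[CV] W. S. Cohn, I. E. Verbitsky, *Nonlinear potential theory on the ball, with applications to exceptional and boundary interpolation sets*, Michigan Math. J. 42 (1995).

[GLY] L. Grafakos, L. Liu, D. Yang, *Vector-valued singular integrals and maximal functions on spaces of homogeneous type*, Math. Scand. 104 (2009).

[Hi] P. Hitczenko, *Best constants in martingale version of Rosenthal's inequality*, Ann. Probab. 18 (1990).

[HK] T. Hytönen, A. Kairema, *Systems of dyadic cubes in a doubling metric space*, Colloq. Math. 126 (2012).

[HZ1] B. Hu, X. Zhou, *A full characterization of the Dirichlet Carleson embedding $\mathrm{id}:\mathcal D^p_{p-1}\to L^p(\mu)$ for $p>2$*, arXiv:2608.31134.

[HZ2] B. Hu, X. Zhou, *The $p$-Bloch–Carleson measure problem for $0<p<\infty$: a complete characterization via Carleson tents*, arXiv:2606.16760.

[KS] R. Kerman, E. Sawyer, *The trace inequality and eigenvalue estimates for Schrödinger operators*, Ann. Inst. Fourier 36 (1986).

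[Lu] D. H. Luecking, *Embedding theorems for spaces of analytic functions via Khinchine's inequality*, Michigan Math. J. 40 (1993).

[Ma] B. Maurey, *Théorèmes de factorisation pour les opérateurs linéaires à valeurs dans les espaces $L^p$*, Astérisque 11 (1974).

[OF] J. M. Ortega, J. Fàbrega, *Holomorphic Triebel–Lizorkin spaces*, J. Funct. Anal. 151 (1997).

[Ru] W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.

[Tc] E. Tchoundja, *Carleson measures for the generalized Bergman spaces via a $T(1)$-type theorem*, Ark. Mat. 46 (2008).

[VW] A. Volberg, B. D. Wick, *Bergman-type singular operators and the characterization of Carleson measures for Besov–Sobolev spaces on the complex ball*, Amer. J. Math. 134 (2012); arXiv:0910.1142.
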